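# The Eisenbud–Goto conjecture holds for subspace arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a union of $d$ linear subspaces of projective space that is connected in codimension one and has codimension $c$ in its span. We prove that $\operatorname{reg} I_X\le d-c+1$. This settles the Eisenbud–Goto conjecture for subspace arrangements, in every dimension and characteristic. The result follows from a bound for arbitrary arrangements with multiplicities, which also contains the Derksen–Sidman theorem. We then show that the conjecture fails as soon as one component is allowed to be a quadric.

## 1. Introduction

Eisenbud and Goto [EG] conjectured that a nondegenerate variety $X\subset\mathbb P^n$ over an algebraically closed field satisfies

$$\operatorname{reg} I_X\le \deg X-\operatorname{codim}X+1. \tag{EG}$$

They further conjectured the same bound for reduced equidimensional $X$ that are *connected in codimension one*; see [Gi] and [EU, §3]. This means that the *dual graph* of $X$ is connected. The vertices of this graph are the irreducible components, and two are adjacent when they meet in codimension one.

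McCullough and Peeva [MP] disproved (EG), and Han and Kwak [HK] found counterexamples among surfaces. The problem is now to determine for which natural classes it holds. We settle it for unions of linear spaces, where $\deg X$ is the number $d$ of components.

### Previous results

The best known bound for arrangements of arbitrary dimension and position is that of Derksen and Sidman [DS1], who answered a question of Sturmfels:
$$\operatorname{reg} I_X\le d.$$
Their approximation method [DS2] likewise gives the bound $\sum m_i$ for an intersection of $m_i$-th powers of linear ideals. These bounds lack the codimension term of (EG).

For arrangements, (EG) was known in the following special cases:

- arithmetically Cohen–Macaulay arrangements [EG];
- coordinate arrangements, by Frühbis-Krüger and Terai [FT, Te], and more generally those with a radical initial ideal, by Varbaro [Va];
- arrangements of lines, by Giaimo's theorem on connected curves [Gi];
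- arrangements of minimal degree, which are $2$-regular; see Eisenbud, Green, Hulek and Popescu [EGHP].

Conca and Tsakiris [CT], and then Hong, Huang and Tsakiris [HHT], recently improved the Derksen–Sidman bound for *generic* subspaces. Their theorems do not cover arrangements with prescribed incidences.

### New results

**Theorem A.** *Let $X_1,\dots,X_d\subset\mathbb P^n$ be distinct linear subspaces of the same dimension, over any field. Suppose that $X=\bigcup X_i$ is connected in codimension one, and let $c$ be the codimension of $X$ in its linear span. Then*
$$\operatorname{reg} I_X\le d-c+1 .$$
*More generally, for all $m_1,\dots,m_d\ge1$,*
$$\operatorname{reg}\big(I_{X_1}^{m_1}\cap\dots\cap I_{X_d}^{m_d}\big)\le m_1+\dots+m_d-c+1 .$$

The first bound is attained for all $d>c\ge1$, in every dimension (Section 4). Theorem A is a special case of Theorem B in Section 2, which needs neither equidimensionality nor connectedness.

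The hypothesis that all components are linear cannot be relaxed.

**Theorem C.** *Over any algebraically closed field and for every $k\ge3$, there is a reduced nondegenerate $X\subset\mathbb P^9$ of pure dimension $5$, connected in codimension one, whose components are $4k+1$ linear spaces and one quadric, such that*
$$\operatorname{reg} I_X\ge k^2+2k>4k=\deg X-\operatorname{codim}X+1.$$

### Method

Our use of colons and hyperplane restrictions parallels that of Tohăneanu and Xie [TX, Theorem 2.3] in their proof of the Geramita–Harbourne–Migliore conjecture. They place the ideals of interest in a larger family that is closed under restriction to a hyperplane and under colon by suitable linear forms. The colon is computed on powers of linear primes, one prime at a time, and it lowers the predicted regularity by exactly one.

In our setting such a colon removes a component, which can destroy connectedness in codimension one. We repair this by keeping the removed component as a *virtual* vertex of a spanning tree. A virtual vertex imposes no condition on the ideal, and its subspace can be enlarged freely. With the right weight on virtual vertices, the predicted regularity again drops by one. When this move is unavailable, we use the colon in the opposite direction and enlarge a component.

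To connect these special linear forms with a general hyperplane section, we use the annihilator argument of Conca and Herzog [CH] and of Derksen and Sidman [DS1, DS2].

### Conventions

Regularity and finite intersections of ideals are compatible with field extension, so we assume that the ground field $K$ is infinite. Let $V$ be a finite-dimensional vector space and $S=\operatorname{Sym}V^*$, with irrelevant ideal $\mathfrak m$. For a subspace $L\subseteq V$, let $I(L)$ be the ideal generated by the linear forms vanishing on $L$. The zeroth power of every ideal is $S$. We put $\operatorname{reg}0=-\infty$ and $a_+=\max(a,0)$.

We use three standard facts; see [Ei].

**(F1)** For an exact sequence $0\to A\to B\to C\to0$ of finitely generated graded modules,
$$\operatorname{reg}B\le\max(\operatorname{reg}A,\operatorname{reg}C),\qquad \operatorname{reg}C\le\max(\operatorname{reg}B,\operatorname{reg}A-1).$$

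**(F2)** For modules over polynomial rings in disjoint sets of variables, $\operatorname{reg}(A\otimes_KB)=\operatorname{reg}A+\operatorname{reg}B$. Also $\operatorname{reg}I(L)^m\le m$.

**(F3)** Suppose $\dim V\ge2$, and let $I$ be a homogeneous ideal with sheaf $\mathcal I$ on $\operatorname{Proj}S$. Then $\operatorname{reg}I\le b$ if and only if $I_j=(I^{\rm sat})_j$ for $j\ge b$ and $H^i(\mathcal I(j))=0$ for $i\ge1$, $j\ge b-i$.

## 2. Trees of subspaces

A *configuration* $\mathcal A$ in $V$ is a nonempty finite tree $T$ together with a subspace $L_v\subseteq V$ and an integer $m_v\ge0$ for each vertex $v$. No relation among the subspaces is required. We call $v$ *real* if $m_v\ge1$ and *virtual* if $m_v=0$. Put

$$I(\mathcal A)=\bigcap_v I(L_v)^{m_v},$$

$$\delta(\mathcal A)=\sum_v\dim L_v-\sum_{uv\in E(T)}\dim(L_u\cap L_v)-\dim\sum_vL_v .$$

Define the weight of a vertex, and the predicted regularity, by

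$$\omega(v)=\begin{cases}m_v-1&\text{if $v$ is real},\\ (\deg_T v-2)_+&\text{if $v$ is virtual},\end{cases}
\qquad b(\mathcal A)=2+\delta(\mathcal A)+\sum_v\omega(v).$$

**Theorem B.** *Every configuration satisfies $\operatorname{reg}I(\mathcal A)\le b(\mathcal A)$.*

**Example 2.1.** Take a star whose centre is virtual and carries $V$, and whose $g\ge2$ leaves carry subspaces $L_i$ with multiplicities $m_i\ge1$. Then $\delta=0$ and $b=2+\sum(m_i-1)+(g-2)$. So Theorem B in $V$ gives the Derksen–Sidman bound in $V$:

$$\operatorname{reg}\bigcap_{i=1}^g I(L_i)^{m_i}\le\sum_{i=1}^g m_i. \tag{1}$$

For $g=1$, inequality (1) holds by (F2).

The following lemma contains all the linear algebra we need.

**Lemma 2.2.** *Let $\mathcal A$ be a configuration.*

**(a)** *Let $v$ be a leaf with neighbour $u$. Let $\mathcal A-v$ be obtained by deleting $v$, and put $V_0=\sum_{z\ne v}L_z$. Then*
$$\delta(\mathcal A)-\delta(\mathcal A-v)=\dim\frac{L_v\cap V_0}{L_v\cap L_u}.$$
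*In particular $\delta(\mathcal A)\ge0$.*

**(b)** *For a subspace $H\subseteq V$, let $\mathcal A\cap H$ be the configuration in $H$ with subspaces $L_v\cap H$ and the same tree and multiplicities. Then $\delta(\mathcal A\cap H)\le\delta(\mathcal A)$.*

**(c)** *If $u$ has exactly two neighbours, deleting $u$ and joining those neighbours does not increase $\delta$.*

**(d)** *If $uv$ is an edge and $L_u\subseteq L_v$, deleting $u$ and joining its other neighbours to $v$ does not increase $\delta$.*

**(e)** *If $uv$ is an edge and $q\in L_u\setminus L_v$, replacing $L_v$ by $L_v+Kq$ does not increase $\delta$.*

**(f)** *Let $v$ have degree $g\ge1$, and let $P$ be a subspace containing $L_v$ as a hyperplane. Suppose that $L_u\subseteq P$ and $L_u\not\subseteq L_v$ for every neighbour $u$ of $v$. Then replacing $L_v$ by $P$ changes $\delta$ to $\delta+1-g$.*

*Proof.* (a) The formula follows from $\dim(V_0+L_v)-\dim V_0=\dim L_v-\dim(L_v\cap V_0)$. A one-vertex configuration has $\delta=0$, so $\delta\ge0$ by induction.

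(b) For a leaf $v$ as in (a), the natural map
$$\frac{(L_v\cap H)\cap\sum_{z\ne v}(L_z\cap H)}{L_v\cap L_u\cap H}\longrightarrow\frac{L_v\cap V_0}{L_v\cap L_u}$$
is injective. Apply (a) and induct on the number of vertices.

(c) Let $v,v'$ be the neighbours of $u$. Put $A=L_u\cap L_v$, $B=L_u\cap L_{v'}$ and $V_0=\sum_{z\ne u}L_z$. The old value of $\delta$ minus the new one is
$$\dim(L_u\cap V_0)+\dim(L_v\cap L_{v'})-\dim A-\dim B.$$
This is nonnegative because $A+B\subseteq L_u\cap V_0$ and $A\cap B\subseteq L_v\cap L_{v'}$.

(d) The terms for the vertex $u$ and the edge $uv$ cancel. The total span is unchanged. For each other neighbour $z$ of $u$, the intersection $L_z\cap L_u$ is replaced by $L_z\cap L_v$, which contains it.

(e) Both $\dim L_v$ and $\dim(L_u\cap L_v)$ increase by one. No other intersection shrinks, and the total span is unchanged.

(f) The dimension of $L_v$ increases by one, and so does the dimension of each of the $g$ intersections at $v$. The total span is unchanged, since $P=L_v+L_u$ for any neighbour $u$. ∎

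## 3. Proof of Theorem B

We use lexicographic induction on the pair $(\dim V,\kappa(\mathcal A))$, where
$$\kappa(\mathcal A)=\sum_v\big(1+m_v+\operatorname{codim}_VL_v\big).$$
Write $I=I(\mathcal A)$ and $b=b(\mathcal A)$. By Lemma 2.2(a),

$$b\ge2+\sum_v(m_v-1)_+ . \tag{2}$$

In particular $m_v<b$ for all $v$.

If $\dim V\le1$ or $T$ has one vertex, then $I=I(L_v)^{m_v}$ for some $v$, and (F2) applies. So assume that $\dim V\ge2$ and that $T$ has at least two vertices. By induction, Theorem B and inequality (1) hold in every space of smaller dimension.

### Step 1. Redundant vertices

We may assume the following two conditions.

**(R1)** *Every virtual vertex has degree at least $3$.*

**(R2)** *There is no edge $uv$ with $L_u\subseteq L_v$ and $m_u\le1\le m_v$.*

If (R1) fails, remove the offending vertex as in Lemma 2.2(a) or (c). If (R2) fails, remove $u$ as in Lemma 2.2(d); here $I(L_v)^{m_v}\subseteq I(L_u)^{m_u}$.

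In both cases $I$ is unchanged, $\kappa$ decreases, and $\delta$ does not increase. No weight increases either, because the only vertex whose degree can increase is the real vertex $v$ in (R2). So induction gives $\operatorname{reg}I\le b$.

### Step 2. Leaves

We may also assume:

**(R3)** *If $v$ is a leaf with $m_v=1$, then $b(\mathcal A-v)\le b-1$.*

Suppose that a leaf $v$ with neighbour $u$ violates (R3). We prove $\operatorname{reg}I\le b$ directly.

Deleting $v$ increases neither $\delta$ nor any weight, so it leaves all of them unchanged. By (R1), the weight of $u$ would drop if $u$ were virtual. Hence $u$ is real. By Lemma 2.2(a), with $V_0=\sum_{z\ne v}L_z$,
$$E:=L_v\cap L_u=L_v\cap V_0 .$$
Write $L_v=E\oplus N$. Then $N\cap V_0=0$. Also $N\ne0$, since (R2) excludes $L_v\subseteq L_u$. Choose $V'\supseteq V_0$ with $V=V'\oplus N$, so that $\dim V'<\dim V$.

We have $S=S'\otimes_KQ$, where $S'=\operatorname{Sym}V'^*$ and $Q=\operatorname{Sym}N^*$. Let $\mathfrak n$ be the irrelevant ideal of $Q$, and write $I'(L)\subseteq S'$ for the ideal of a subspace $L\subseteq V'$. Then
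$$I(L_v)=I'(E)S,\qquad I(L_z)=I'(L_z)S+\mathfrak nS\quad(z\ne v).$$
Decomposing by degree in $Q$ gives

$$I=\bigoplus_{j\ge0}J_j\otimes Q_j,\qquad J_j=I'(E)\cap\bigcap_{z\ne v}I'(L_z)^{(m_z-j)_+}.$$

The ideals $J_j$ increase with $j$, and they are constant for $j\ge\mu:=\max_{z\ne v}m_z$. We claim that

$$\operatorname{reg}J_j+j\le b\qquad(0\le j\le\mu). \tag{3}$$

Since $u$ is real and $E\subseteq L_u$, the factor $I'(E)$ is redundant in $J_0$. Thus $J_0$ is the ideal of $\mathcal A-v$ regarded as a configuration in $V'$, and induction gives (3) for $j=0$.

For $1\le j\le\mu$, inequality (1) in $V'$ gives
$$\operatorname{reg}J_j+j\le1+j+\sum_{z\ne v}(m_z-j)_+\le2+\sum_{z\ne v}(m_z-1)_+\le b .$$
For the middle inequality, combine $j$ with one summand for which $m_z=\mu$. The last inequality is (2). This proves (3).

Now consider the ideals $F_i=\bigoplus_jJ_{\min(i,j)}\otimes Q_j$. They form a filtration
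$$J_0S=F_0\subseteq F_1\subseteq\dots\subseteq F_\mu=I,\qquad F_i/F_{i-1}\cong(J_i/J_{i-1})\otimes_K\mathfrak n^i .$$
By (F1), (F2) and (3), we have $\operatorname{reg}F_0\le b$ and
$$\operatorname{reg}(F_i/F_{i-1})\le\max(\operatorname{reg}J_i+i,\ \operatorname{reg}J_{i-1}+i-1)\le b .$$
Hence $\operatorname{reg}I\le b$.

### Step 3. Cones

We may also assume:

**(R4)** *For every nonzero $p\in V$ there is a real vertex $v$ with $p\notin L_v$.*

Otherwise, take a nonzero $p$ lying in $L_v$ for every real $v$, and write $V=H\oplus Kp$. Then $L_v=(L_v\cap H)\oplus Kp$ for every real $v$. So $I$ is obtained from $I(\mathcal A\cap H)$ by adjoining a variable to the ring. Induction and Lemma 2.2(b) give $\operatorname{reg}I\le b$.

### Step 4. Restriction to a general hyperplane

Let $\mathcal I$ and $\mathcal I_v$ be the sheaves of $I$ and $I(L_v)^{m_v}$ on $\operatorname{Proj}S$. Define $\mathcal C$ by the exact sequence
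$$0\to\mathcal O/\mathcal I\to\bigoplus_v\mathcal O/\mathcal I_v\to\mathcal C\to0 .$$
Choose a nonzero linear form $x$ that vanishes at no associated point of $\mathcal O/\mathcal I$ or $\mathcal C$, and let $H=\ker x$.

The sequence stays exact on $\mathbb P(H)$, because $x$ is a nonzerodivisor on $\mathcal C$. Hence the image of $\mathcal I$ in $\mathcal O_{\mathbb P(H)}$ is the intersection of the images of the $\mathcal I_v$. This is the sheaf $\mathcal J$ of $I(\mathcal A\cap H)$. Since $x$ is also a nonzerodivisor on $\mathcal O/\mathcal I$, we obtain exact sequences

$$0\to\mathcal I(j-1)\xrightarrow{\ x\ }\mathcal I(j)\to\mathcal J(j)\to0. \tag{4}$$

By induction and Lemma 2.2(b), $H^i(\mathcal J(j))=0$ for $i\ge1$ and $j\ge b-i$.

For $i\ge2$ and $j\ge b-i$, sequence (4) shows that $H^i(\mathcal I(j))\to H^i(\mathcal I(j+1))$ is injective. By Serre vanishing, all these groups are zero.

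The saturation of $I$ is obtained by omitting the factors with $L_v=0$. These factors are $\mathfrak m^{m_v}$ with $m_v<b$, so $I$ is saturated in degrees $\ge b$.

Put $M_j=H^1(\mathcal I(j))$. By (F3), it remains to prove that $M_j=0$ for $j\ge b-1$. By (4), $M_j=xM_{j-1}$ in this range. It therefore suffices to show that the linear subspace
$$U=\{y\in V^*: yM_{b-2}=0\}$$
is all of $V^*$.

### Step 5. Colons by linear forms

There are two ways to show that a linear form $y$ belongs to $U$.

**(Down)** *If $I\subseteq I'\subseteq I:y$ and $\operatorname{reg}I'\le b-1$, then $y\in U$.* Indeed, multiplication by $y$ factors as
$$M_{b-2}\to H^1(\mathcal I'(b-2))\xrightarrow{\ y\ }M_{b-1},$$
and the middle group vanishes.

**(Up)** *If $I'\subseteq I\subseteq I':y$ and $\operatorname{reg}I'\le b$, then $y\in U$.* Here multiplication by $y$ factors as
$$M_{b-2}\xrightarrow{\ y\ }H^1(\mathcal I'(b-1))\to M_{b-1},$$
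and again the middle group vanishes.

Fix a nonzero $p\in V$. We will find $y\in U$ with $y(p)\ne0$. As $p$ is arbitrary, this proves $U=V^*$.

In each case below we construct a configuration $\mathcal A'$ in $V$ with $\kappa(\mathcal A')<\kappa(\mathcal A)$. By induction, its ideal $I'=I(\mathcal A')$ satisfies $\operatorname{reg}I'\le b(\mathcal A')$.

**Case 1: some vertex $v$ has $m_v\ge2$ and $p\notin L_v$.**

Choose a linear form $y\in I(L_v)$ with $y(p)\ne0$. Obtain $\mathcal A'$ by lowering $m_v$ by one. Then $b(\mathcal A')=b-1$ and $I\subseteq I'\subseteq I:y$, so (Down) applies.

Assume from now on that Case 1 does not occur. By (R4) there is a real vertex $v$ with $p\notin L_v$, and necessarily $m_v=1$. Put $P=L_v+Kp$.

**Case 2: $v$ is a leaf.**

Choose a linear form $y\in I(L_v)$ with $y(p)\ne0$, and let $\mathcal A'=\mathcal A-v$. Then $I\subseteq I'\subseteq I:y$, and $b(\mathcal A')\le b-1$ by (R3). So (Down) applies.

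**Case 3: $v$ has a neighbour $u$ with $L_u\not\subseteq P$.**

Choose $q\in L_u\setminus P$. Then $p$ and $q$ are linearly independent modulo $L_v$. So there is a linear form $y$ vanishing on $L_v+Kq$ with $y(p)\ne0$.

Obtain $\mathcal A'$ by replacing $L_v$ with $L_v+Kq$. By Lemma 2.2(e), $b(\mathcal A')\le b$. Since $m_v=1$, we have $I'=I\cap I(L_v+Kq)$. Hence $I'\subseteq I\subseteq I':y$, and (Up) applies.

**Case 4: $v$ has degree $g\ge2$, and $L_u\subseteq P$ for every neighbour $u$.**

No neighbour satisfies $L_u\subseteq L_v$. Otherwise $p\notin L_u$, so $m_u\le1$ because Case 1 does not occur, and this contradicts (R2).

Obtain $\mathcal A'$ by making $v$ virtual and replacing $L_v$ with $P$. By Lemma 2.2(f), $\delta$ changes by $1-g$. The weight of $v$ changes from $0$ to $g-2$. Therefore
$$b(\mathcal A')=b+(1-g)+(g-2)=b-1 .$$
Choose a linear form $y\in I(L_v)$ with $y(p)\ne0$. Since $I=I'\cap I(L_v)$, we have $I\subseteq I'\subseteq I:y$, and (Down) applies.

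The four cases are exhaustive. Thus $U=V^*$, and Theorem B is proved. ∎

## 4. Theorem A, sharpness and further consequences

*Proof of Theorem A.* Write $X_i=\mathbb P(L_i)$ with $\dim L_i=r$. Choose a spanning tree of the dual graph, and give vertex $i$ the subspace $L_i$ and the multiplicity $m_i$. The $d-1$ intersections along edges have dimension $r-1$, and the total span has dimension $r+c$. Hence
$$\delta=dr-(d-1)(r-1)-(r+c)=d-c-1 .$$
All vertices are real, so
$$b=2+(d-c-1)+\sum_i(m_i-1)=\sum_im_i-c+1 .$$
Now apply Theorem B. ∎

**Sharpness.** Let $d>c\ge1$. In $\mathbb P^c$, take $d-c+1$ points on a line $\Lambda$, and $c-1$ further points so that the whole set spans. Give the points on $\Lambda$ arbitrary multiplicities, and give the others multiplicity one.

The resulting scheme meets $\Lambda$ in a finite scheme of length $\sum m_i-c+1$. Its ideal therefore has a minimal generator of at least this degree, and equality holds in Theorem A. Cones over this scheme have the same regularity, and any two of their components meet in codimension one. So the bound is attained in every dimension.

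Theorem B also applies to arrangements that are not connected in codimension one. In the next statement, $\dim\emptyset=-1$.

**Corollary 4.1.** *Let $X_1,\dots,X_d\subset\mathbb P^n$ be arbitrary linear subspaces, with union $X$ and span $\langle X\rangle$. Put*
$$e_i=\min_{j<i}\big(\dim X_i-\dim(X_i\cap X_j)\big)\qquad(2\le i\le d).$$
*Then*
$$\operatorname{reg}I_X\le2+e_2+\dots+e_d-(\dim\langle X\rangle-\dim X_1).$$

*Proof.* Join each $i\ge2$ to an index $j<i$ attaining the minimum. This gives a tree with $\delta=\sum e_i-(\dim\langle X\rangle-\dim X_1)$. Apply Theorem B with all multiplicities equal to one. ∎

An ordered arrangement is *linearly joined* if each member after the first meets the span of its predecessors inside a single predecessor. Such arrangements are $2$-regular [EGHP]. Theorem B controls all their finite projections.

**Corollary 4.2.** *Let $X$ be the image of a linearly joined subspace arrangement under projection from a disjoint $\mathbb P^{t-1}$. Then $\operatorname{reg}I_X\le t+2$.*

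*Proof.* Join each member to a predecessor as in the definition. By Lemma 2.2(a), the resulting tree has $\delta=0$. Projection preserves the dimension of each member, does not decrease the dimensions of their intersections, and lowers the dimension of the span by at most $t$. So the image configuration has $\delta\le t$. ∎

## 5. Proof of Theorem C

We first construct a ring with a torsion element of high degree. We then embed it, with a shift, in the coordinate ring of the intersection of two parts of $X$. The use of a linear section and the Mayer–Vietoris sequence is modelled on Giaimo's example in [EU, §3], which is not connected in codimension one.

### The auxiliary ring

In $A=K[x_0,x_1,x_2]$, let $f_1,f_2$ each be a product of $k$ general linear forms. They define a reduced complete intersection $\Gamma$ of $k^2$ points. Let $f_3$ be a product of $2k-1$ pairwise nonproportional linear forms, none of which vanishes at a point of $\Gamma$.

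Fix a representative vector for each $\gamma\in\Gamma$. After a general change of coordinates in $A$, the forms
$$\lambda_\gamma=x_1(\gamma)s+x_2(\gamma)t\in K[s,t]$$
are nonzero and pairwise nonproportional. Put
$$R=A[s,t],\qquad f_4=x_1s+x_2t,\qquad D=R/(f_1,f_2,f_3,f_4).$$
The ring $D$ is bigraded by degree in the $x_i$ and degree in $s,t$.

The coordinate ring $B=A/(f_1,f_2)$ of $\Gamma$ has Hilbert series $(1+z+\dots+z^{k-1})^2/(1-z)$. So evaluation identifies $B_j$ with $K^\Gamma$ for all $j\ge2k-2$. Using this for $j=2k-2$ and $j=2k-1$, we obtain

$$D_{(2k-1,\,i)}\cong\operatorname{coker}\Big(K[s,t]_i\longrightarrow\bigoplus_{\gamma\in\Gamma}\big(K[s,t]/(\lambda_\gamma)\big)_i\Big),\qquad h\mapsto\big(f_3(\gamma)h\big)_\gamma .$$

Up to nonzero scalars, this map evaluates binary forms of degree $i$ at $k^2$ distinct points of $\mathbb P^1$. Hence
$$\dim D_{(2k-1,\,i)}=(k^2-i-1)_+ .$$

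Choose a nonzero $\xi\in D_{(2k-1,\,k^2-2)}$. It is killed by $s$ and $t$. It is also killed by a power of $(x_0,x_1,x_2)$, because $f_1,f_2,f_3$ have no common zero in $\mathbb P^2$. Thus $\xi$ is killed by a power of the irrelevant ideal, and its total degree is $k^2+2k-3$.

### The scheme

In the ten-variable ring $S=R[w,y_1,y_2,y_3,y_4]$, consider the ideals

$$P_0=(y_1,y_2,y_3,y_4),\qquad P_i=(f_i)+(y_j:j\ne i)\quad(1\le i\le4),$$
$$P_\infty=(w,\ y_1-y_2,\ y_2-y_3,\ y_3-y_4).$$

They are radical and of pure codimension $4$. Let $X\subset\mathbb P^9$ be the union of their zero sets.

The components of $X$ are $2+k+k+(2k-1)=4k+1$ linear spaces and the irreducible quadric defined by $P_4$. Every component other than the zero set of $P_0$ meets that zero set in codimension one. So $X$ is connected in codimension one, and $\deg X=4k+3$.

Comparing coefficients of monomials in the $y_i$ gives
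$$J:=P_0\cap P_1\cap\dots\cap P_4=(y_iy_j:i<j)+(y_1f_1,\dots,y_4f_4).$$
This ideal contains no nonzero linear form, so $X$ is nondegenerate. Moreover,
$$S/(J+P_\infty)\cong R[y]/(y^2,yf_1,\dots,yf_4),$$
and the ideal generated by $y$ in this ring is isomorphic to $D(-1)$. Thus $y\xi$ is a nonzero element of $H^0_{\mathfrak m}(S/(J+P_\infty))$ of degree $k^2+2k-2$.

Finally, consider the exact sequence
$$0\to S/I_X\to S/J\oplus S/P_\infty\to S/(J+P_\infty)\to0 .$$
The middle term has $H^0_{\mathfrak m}=0$, since both summands are reduced and of positive dimension. Hence $H^1_{\mathfrak m}(S/I_X)$ is nonzero in degree $k^2+2k-2$. Therefore
$$\operatorname{reg}I_X=\operatorname{reg}(S/I_X)+1\ge k^2+2k .$$
On the other hand, $\deg X-\operatorname{codim}X+1=(4k+3)-4+1=4k$, which is smaller for $k\ge3$. ∎

## References

[CH] A. Conca and J. Herzog, *Castelnuovo–Mumford regularity of products of ideals*, Collect. Math. 54 (2003), 137–152.

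[CT] A. Conca and M. C. Tsakiris, *On the Castelnuovo–Mumford regularity of subspace arrangements*, J. Eur. Math. Soc. (2026); arXiv:2402.02305.

[DS1] H. Derksen and J. Sidman, *A sharp bound for the Castelnuovo–Mumford regularity of subspace arrangements*, Adv. Math. 172 (2002), 151–157.

[DS2] H. Derksen and J. Sidman, *Castelnuovo–Mumford regularity by approximation*, Adv. Math. 188 (2004), 104–123.

[Ei] D. Eisenbud, *The Geometry of Syzygies*, Graduate Texts in Mathematics 229, Springer, 2005.

[EG] D. Eisenbud and S. Goto, *Linear free resolutions and minimal multiplicity*, J. Algebra 88 (1984), 89–133.

[EGHP] D. Eisenbud, M. Green, K. Hulek and S. Popescu, *Small schemes and varieties of minimal degree*, Amer. J. Math. 128 (2006), 1363–1389.

[EU] D. Eisenbud and B. Ulrich, *Stabilization of the regularity of powers of an ideal*, arXiv:1012.0951.

[FT] A. Frühbis-Krüger and N. Terai, *Bounds for the regularity of monomial ideals*, Le Matematiche 53 (1998), Supplemento, 83–97.

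[Gi] D. Giaimo, *On the Castelnuovo–Mumford regularity of connected curves*, Trans. Amer. Math. Soc. 358 (2006), 267–284.

[HK] J. I. Han and S. Kwak, *Surface counterexamples to the Eisenbud–Goto conjecture*, Trans. Amer. Math. Soc. (2024).

[HHT] X. Hong, Y.-S. Huang and M. C. Tsakiris, *A sublinear bound for the regularity of subspace arrangements*, arXiv:2607.18892.

[MP] J. McCullough and I. Peeva, *Counterexamples to the Eisenbud–Goto regularity conjecture*, J. Amer. Math. Soc. 31 (2018), 473–496.

[Te] N. Terai, *Eisenbud–Goto inequality for Stanley–Reisner rings*, in Geometric and Combinatorial Aspects of Commutative Algebra, Lecture Notes in Pure and Appl. Math. 217, Dekker, 2001.

[TX] Ş. O. Tohăneanu and Y. Xie, *On the Geramita–Harbourne–Migliore conjecture*, arXiv preprint, June 2019.

[Va] M. Varbaro, *Gröbner deformations, connectedness and cohomological dimension*, arXiv:0802.1800.
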